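\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\oA}{\overline{\mathcal A}{}^{\Sigma}_g}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}

\title{Universal families over toroidal compactifications of $\mathcal A_g$}
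\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{moduli space, abelian variety, toroidal compactification, stable pair, quadratic form}
\subjclass[2020]{Primary 14K10; Secondary 14D06, 14M27, 11H55}

\begin{document}

\begin{abstract}
We determine the projective toroidal compactifications of $\cA_g$ over which, after a finite cover, the universal
abelian variety extends to a flat projective family of reduced varieties with an action of the universal semiabelian
scheme. Such a family exists if and only if quadratic forms can be written as nonnegative combinations of squares,
equivariantly and linearly on every cone of the fan. The same criterion governs semi-log canonical Calabi--Yau
families. The obstruction is global: for every $g\ge2$ there is a compactification with no such family that is covered
by two open sets each having one. We also find a second obstruction, to being a moduli space of stable pairs. For
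$g\geq4$ it excludes every small toroidal modification of the perfect cone compactification, including those that
have a universal family.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\cA_g(n)$, $n\ge3$, be the moduli space of complex principally polarized abelian varieties of dimension $g$ with
level $n$ structure, and let $A\to\cA_g(n)$ be the universal abelian scheme. Each admissible fan $\Sigma$ of
quadratic forms gives a toroidal compactification $\oA(n)$ \cite{AMRT,Nam80}, over which $A$ extends to a semiabelian
scheme $G$ \cite{FC}. The boundary fibers of $G$ are not compact, and one would like to compactify them in a flat
family without changing $\Sigma$. It is a long-standing question for which fans this can be done, and which fans
besides the second Voronoi fan have a modular meaning; see \cite[Section 4]{Gru}.

In this paper we answer the first question, for projective fans and projective families, and obtain a new restriction
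on the second. We first say which families we consider.

\begin{definition}\label{def:model}
Let $S$ be a normal variety with a dominant morphism to $\oA(n)$, and let $S^\circ$ be the preimage of $\cA_g(n)$. A
\emph{model} over $S$ is a flat projective morphism $f:\cX\to S$ with reduced fibers whose restriction to $S^\circ$ is
the pullback of $A$. It is \emph{equivariant} if the translation action extends to an action of $G_S$. It is
\emph{Calabi--Yau} if $f$ is locally stable in the sense of \cite{Kol} and $K_{\cX/S}\sim_{\bQ,S}0$.
\end{definition}

A \emph{Selling decomposition} on $\Sigma$ is a way of writing each form $B$ in the support of $\Sigma$ as
\[
    B=\sum_{\ell}\lambda_\ell(B)\,\ell^2,\qquad \lambda_\ell(B)\ge0,
\]
with $\ell$ ranging over primitive integral linear forms, that is equivariant and is linear on each cone of $\Sigma$
(Definition~\ref{def:selling}). The prototype is Selling's reduction of binary and ternary forms \cite{Sel}. Our main
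result is the following.

\begin{theorem}[Propositions \ref{prop:construct} and \ref{prop:necessary}]\label{thm:main}
For a projective fan $\Sigma$ of level $n$, the following are equivalent.
\begin{enumerate}
    \item $\Sigma$ has a Selling decomposition.
    \item For all sufficiently divisible $n'$, there is a model over $\oA(n')$ that is both equivariant and
        Calabi--Yau.
    \item Over some normal finite cover of $\oA(n)$ there is a model that is either equivariant or Calabi--Yau.
\end{enumerate}
\end{theorem}

A form of rank at least two is a sum of squares in many ways, and different cones through one ray can demand
different ways. As a result, the existence of a family cannot be decided from the local structure of the
compactification.

\begin{theorem}[Section \ref{sec:global}]\label{thm:global}
For every $g\ge2$ there are a level $n$ and a projective fan $\Sigma$ with the following properties. The space
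$\oA(n)$ is the union of two Zariski open sets, each carrying an equivariant Calabi--Yau model. No finite cover of
$\oA(n)$ carries a model that is equivariant or Calabi--Yau.
\end{theorem}

A moduli space of Koll\'ar--Shepherd-Barron--Alexeev (KSBA) stable pairs must also accommodate a divisor. Let $\cD$ be
an effective divisor on $A$ that is nonzero on the generic fiber. For $0<\epsilon\ll1$, the pairs
$(A_t,\epsilon\cD_t)$ define a rational map from $\cA_g(n)$ to the coarse moduli space of stable pairs
\cite{Kol,KX}. We say that $\oA(n)$ \emph{supports stable pairs} if, for some $\cD$, this map extends to a morphism on
$\oA(n)$.

\begin{theorem}[Section \ref{sec:pairs}]\label{thm:pairs}
Let $g\ge4$, and let $\Sigma$ be a projective fan of any level $n$ that subdivides the perfect cone fan without adding
rays. Then $\oA(n)$ does not support stable pairs. This is so even when $\Sigma$ is simplicial, in which case it
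satisfies the conditions of Theorem~\ref{thm:main}.
\end{theorem}

\begin{remark}
The restriction to small weights is harmless. If the general pair $(A_t,c\cD_t)$ is klt, then the normalized
compactification for the weight $c$ maps to the one for the weight $\epsilon$ by wall crossing \cite{ABIP}. So
Theorem~\ref{thm:pairs} rules out all such weights. The perfect cone fan is of particular interest because of its
role in the birational geometry of $\cA_g$ \cite{SB}. We do not classify the fans that support stable pairs.
\end{remark}

The closest earlier results are constructions of families over particular bases.
\begin{itemize}
    \item For the second Voronoi fan, families were built by Namikawa \cite{Nam76}, Alexeev and Nakamura \cite{AN},
        and Alexeev \cite{Ale}, who also identified the base with a normalized moduli space of stable pairs. See also
        Olsson \cite{Ols}.
    \item Faltings and Chai \cite[Chapter VI]{FC} compactify $A$ toroidally. Such a compactification can be made
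        equidimensional after refining the fan of the base \cite{AK,Lan}.
    \item Engel, de Gaay Fortman, and Schreieder \cite{EFS} present Mumford's construction \cite{Mum} over a polydisk
        or a single cone, starting from convex piecewise linear functions. They use hyperplane arrangements to
        extend families with matroidal monodromy. Our Section~\ref{sec:construct} is a global form of this
        construction, for arrangements that need not be dicings in the sense of \cite{ER}.
\end{itemize}

\subsection{Outline}

Section~\ref{sec:toroidal} recalls the toroidal charts and Mumford's construction, and Section~\ref{sec:selling}
introduces Selling decompositions. The proof of Theorem~\ref{thm:main} then has three steps.
\begin{enumerate}
    \item A Selling decomposition gives a periodic hyperplane arrangement for each cone. The dual tilings by
        zonotopes vary linearly, and so define a flat family (Section~\ref{sec:construct}).
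    \item Conversely, a polarized model gives a convex function for each boundary divisor. Flatness forces these
        functions to satisfy every linear relation among the rays of a cone (Section~\ref{sec:necessary}).
    \item Averaging the Hessian of such a function writes a quadratic form as a sum of squares
        (Lemma~\ref{lem:hessian}). This operation is linear, so it produces a Selling decomposition.
\end{enumerate}
Theorems \ref{thm:global} and \ref{thm:pairs} are proved in Sections \ref{sec:global} and \ref{sec:pairs}.

\section{Toroidal compactifications and theta functions}\label{sec:toroidal}

The material in this section is standard; see \cite{AMRT,Nam80,FC,Pin}, and \cite{EFS} for an analytic exposition.

\subsection{Fans and charts}

Let $V=\bZ^{2g}$ with its symplectic form, and let $\Gamma(n)\subset\mathrm{Sp}(V)$ be the principal congruence
subgroup. For a primitive isotropic sublattice $N\subset V$ with dual $M$, let $\cC_N\subset\Sym^2N_\bR$ be the cone of
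positive semidefinite forms on $M_\bR$ with rational kernel. It is generated by the squares $\ell^2$, $\ell\in N$. We
view $B\in\cC_N$ also as a bilinear form and as a map $M_\bR\to N_\bR$. Let $\cC\subset\Sym^2V_\bR$ be the union of
the $\cC_N$.

A \emph{fan of level $n$} is a $\Gamma(n)$-invariant decomposition $\Sigma$ of $\cC$ into rational polyhedral cones,
with finitely many orbits, that is a union of decompositions of the $\cC_N$. It is \emph{projective} if there is an
invariant rational piecewise linear function, positive on $\cC\setminus\{0\}$ and concave on each $\cC_N$, whose
domains of linearity are the cones of $\Sigma$. Then $\oA(n')$ is a normal projective variety for every multiple $n'$
of $n$. Invariant subfans correspond to open subsets.

\begin{notation}\label{not:chart}
Let $N$ be Lagrangian. The cones of $\Sigma$ in $\cC_N$, together with the lattice of $n\bZ$-valued symmetric bilinear
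forms on $M$, define a toric variety. We write $O(\sigma)$ for its orbits, $V(\sigma)$ for their closures, $B_\rho$
for the primitive generator of a ray $\rho$, and $q(m,\mu)$ for the character $B\mapsto B(m,\mu)$. We call $\sigma$
\emph{definite} if it contains a positive definite form on $M_\bR$; in that case $V(\sigma)$ is compact.
\end{notation}

An analytic open subset $\cU_N$ of this toric variety, containing $V(\sigma)$ for every definite $\sigma$, maps to
$\oA(n)$ by a local isomorphism. These charts cover $\oA(n)$. Over the interior of $\cU_N$ we have
$A=(N\otimes\bC^*)/M$, where $\mu\in M$ acts on characters by $w^m\mapsto q(m,\mu)w^m$.

For $d$ even, let $L_d$ be the $(d/2)$-th power of the restriction of the Poincar\'e bundle to the diagonal of
$A\times A$. In the chart $\cU_N$, its sections are the theta functions
\begin{equation}\label{eq:theta}
    F=\sum_{m\in M}F_mw^m,\qquad F_{m+d\mu}=q(m,\mu)\,q(\mu,\mu)^{d/2}F_m.
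\end{equation}
The coefficients $F_m$, for $m$ in a set of representatives of $M/dM$, are arbitrary. For a section over the generic
fiber they are meromorphic functions on $\cU_N$.

\subsection{Mumford's construction}

\begin{theorem}[{\cite{Mum}, \cite[Section VI.1]{FC}, \cite{Pin}}]\label{thm:mumford}
Let $\Sigma'\subset\Sigma$ be an invariant subfan, with corresponding open set $U\subset\oA(n)$. Let
$\widetilde\Sigma$ be a decomposition of $\{(B,u)\mid B\in|\Sigma'|,\ u\in\im B\}$ into rational polyhedral cones,
each mapping into a cone of $\Sigma'$. Suppose that it is invariant under $\Gamma(n)$ and the translations
$(B,u)\mapsto(B,u+B\mu)$, $\mu\in M$, with finitely many orbits. Then $A$ extends to a proper morphism $f:\cX\to U$
with an action of $G$, and $f$ is locally isomorphic to the toric morphism defined by $\widetilde\Sigma\to\Sigma'$.

Suppose moreover that $\Phi$ is a $\Gamma(n)$-invariant rational piecewise linear function with
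\[
    \Phi(B,u+B\mu)=\Phi(B,u)-\langle\mu,u\rangle-\tfrac12B(\mu),
\]
and that over each cone of $\Sigma'$ it is concave, with domains of linearity given by $\widetilde\Sigma$. Then for
sufficiently divisible $d$, the function $d\Phi$ defines an $f$-ample extension of $L_d$.
\end{theorem}

\subsection{N\'eron models along the boundary}\label{sec:neron}

For a ray $\rho$ put $N_\rho=V\cap\im B_\rho$. The stabilizer of $\rho$ in $\Gamma(n)$ preserves a definite form on
$N_\rho$ and is trivial modulo $n\ge3$, so it acts trivially on $N_\rho$. Thus $N_\rho$ is identified with the
cocharacter lattice of the toric part of $G$ at the generic point of the boundary divisor of $\rho$.

Let $S\to\oA(n)$ be a normal finite cover, and let $D\subset S$ be a prime divisor over this boundary divisor, with
ramification index $e_D$. The monodromy pairing along $D$ is $B_D=e_DB_\rho$. The components $Y_u$ of the special
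fiber of the N\'eron model over $\cO_{S,D}$ are indexed by $u\in N_\rho/B_D(N_\rho^\vee)$. The bundle $L_d$ has a
canonical cubical extension $L_d^{\mathrm{can}}$ to the N\'eron model, as a $\bQ$-line bundle \cite{MB}.

In any chart with $N\supset N_\rho$, the component $Y_u$ is obtained by substituting $w=t^uw'$ and setting $t=0$,
where $t$ is a local equation of $D$. A theta function $F$, as a rational section of $L_d^{\mathrm{can}}$, has order
\begin{equation}\label{eq:order}
    \min_{m\in M}\bigl(\ord_DF_m+\langle m,u\rangle\bigr)+\tfrac d2B_D^{-1}(u)
\end{equation}
along $Y_u$. Here $B_D^{-1}$ is the dual form on $\im B_D$. By \eqref{eq:theta}, the expression depends only on the
class of $u$.

\section{Selling decompositions}\label{sec:selling}

From now on, $\ell$ denotes a primitive vector of $V$, taken up to sign.

\begin{definition}\label{def:selling}
A \emph{Selling decomposition} on an invariant subfan $\Sigma'\subset\Sigma$ is a family of functions
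$\lambda_\ell:|\Sigma'|\to\bR_{\ge0}$ with the following properties.
\begin{enumerate}
    \item On each cone, every $\lambda_\ell$ is linear and rational, and all but finitely many vanish.
    \item $B=\sum_\ell\lambda_\ell(B)\ell^2$ for all $B\in|\Sigma'|$.
    \item $\lambda_{\gamma\ell}(\gamma B)=\lambda_\ell(B)$ for all $\gamma\in\Gamma(n)$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rmk:rays}
If $\lambda_\ell(B)>0$ then $\ell\in\im B$. In particular, a form of rank one has only one decomposition. Moreover,
the stabilizer of a ray $\rho$ fixes every decomposition of $B_\rho$, by Section~\ref{sec:neron}. So to give a Selling
decomposition is to write $B_\rho$ as a nonnegative rational combination of squares, for one ray in each orbit, in
such a way that the linear relations among the rays of each cone are respected. For a simplicial fan there are no
relations, and any choice will do.
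\end{remark}

Decompositions into squares arise from convex functions. For $B\in\cC_N$, let $\cP_d(B)$ be the set of convex
piecewise affine functions $\varphi:M_\bR\to\bR$, with rational domains of linearity, such that
\[
    \varphi(x+d\mu)=\varphi(x)+B(x,\mu)+\tfrac d2B(\mu)\qquad\text{for all }\mu\in M.
\]
Equivalently, $\varphi-B/2d$ is $dM$-periodic. Such a function is convex and bounded on each translate of $\ker B$, so
it descends to $M_\bR/\ker B$.

\begin{lemma}\label{lem:hessian}
To each $\varphi\in\cP_d(B)$ one can assign numbers $\Lambda_\ell(\varphi)\ge0$, almost all zero, with
$B=\sum\Lambda_\ell(\varphi)\ell^2$. They depend linearly on $\varphi$ modulo constants, are rational if $\varphi$ is,
and depend only on the induced function on $M_\bR/\ker B$.
\end{lemma}

\begin{proof}
Choose a $dM$-periodic rational subdivision into polytopes on which $\varphi$ is affine. Across a wall $W$ parallel to
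$\ker\ell$, the gradient jumps by $\kappa_W\ell$ with $\kappa_W\ge0$. Let $\delta_W$ be Lebesgue measure on $W$,
normalized by the lattice $M\cap\ker\ell$. The distributional Hessian of $\varphi$ is
$\sum_W\kappa_W\ell_W^2\delta_W$. The Hessian of the periodic function $\varphi-B/2d$ has integral zero over
$M_\bR/dM$. If $M$ has rank $r$, we may therefore take
\[
    \Lambda_\ell(\varphi)=d^{1-r}\sum_{W\parallel\ker\ell}\kappa_W\,\delta_W(W),
\]
with $W$ taken modulo $dM$. This is independent of the subdivision, and the stated properties follow from the formula.
\end{proof}

\section{Construction of the family}\label{sec:construct}

In this section we prove that (1) implies (2) in Theorem~\ref{thm:main}. That (2) implies (3) is clear.

\begin{proposition}\label{prop:construct}
If an invariant subfan $\Sigma'\subset\Sigma$ has a Selling decomposition, then for sufficiently divisible $n'$ the
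corresponding open subset of $\oA(n')$ carries an equivariant Calabi--Yau model.
\end{proposition}

\begin{proof}
Choose $n'$ so that, on the span of every cone, each $\lambda_\ell$ is integral on the lattice of level $n'$. Put
$\beta(t)=\max_{j\in\bZ}(jt-j^2/2)$. This function has integer slopes, bends at $\frac12+\bZ$, and satisfies
$\beta(t+1)=\beta(t)+t+\frac12$. For $B\in|\Sigma'|\cap\cC_N$ and $u\in\im B$, define
\[
    \varphi_B(x)=\sum_\ell\lambda_\ell(B)\beta(\ell(x)),\qquad
    \Phi(B,u)=\min_{x\in M_\bR}\bigl(\varphi_B(x)+\langle x,u\rangle\bigr).
\]
Then $\varphi_B\in\cP_1(B)$. The function $\Phi$ is independent of $N$, is $\Gamma(n)$-invariant, and has the
quasi-periodicity required in Theorem~\ref{thm:mumford}.

Fix a cone $\sigma\in\Sigma'$. Since $\varphi_B(x)$ is linear in $B\in\sigma$, the function $\Phi$ is concave over
$\sigma$. The minimum defining it is attained at $x$ exactly on the set
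\[
    \widetilde\sigma_x=\{(B,u)\mid B\in\sigma,\ -u\in\partial\varphi_B(x)\},
\]
where $\partial$ denotes the subdifferential. Consider the arrangement of hyperplanes $\ell(x)\in\frac12+\bZ$, for
those $\ell$ with $\lambda_\ell|_\sigma\ne0$. On a chamber $E$, the gradient of $\varphi_B$ is $-u_E(B)$, where $u_E$
is an integral linear function of $B$. The set $\widetilde\sigma_x$ is the convex hull of the graphs of the $u_E$, for
the chambers whose closures contain $x$. So it is a rational polyhedral cone, and it depends only on the face of the
arrangement containing $x$. These cones and their faces form the decomposition into domains of linearity of $\Phi$
over $\sigma$. The decompositions agree over common faces, and there are finitely many orbits of cones.
Theorem~\ref{thm:mumford} gives a projective morphism $f:\cX\to U$ with an action of $G$.

We check flatness on the chart of $\widetilde\sigma_x$. For $m\in M$, let $E(m)$ be a chamber whose closure contains
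$x+\epsilon m$ for all small $\epsilon\geq0$. Among the chambers at $x$, it minimizes $\langle m,u_E(B)\rangle$ for
all $B\in\sigma$ simultaneously. Hence the coordinate ring of the chart is free over that of $\sigma$, with basis
\[
    e_m=\chi^{-\langle m,u_{E(m)}\rangle}w^m,\qquad m\in M,
\]
where $\chi^a$ is a character of the base torus restricting to the linear function $a$ on $\sigma$. So $f$ is flat.
The ring of a fiber is $M$-graded, so its nilradical is homogeneous. Since $e_m^k=e_{km}$, the fiber is reduced.

Toric varieties are Cohen--Macaulay, so the fibers of $f$ are too. Away from a subset of codimension two in each
fiber, $f$ is smooth or has local equation $z_1z_2=\chi^{\lambda_\ell}$. There the invariant volume form on
$N\otimes\bC^*$ generates the relative dualizing sheaf, and so it does everywhere. Finally, pull back $f$ to a disk
whose punctured disk maps to $\cA_g(n')$. The result is locally toric, and its toric boundary is the reduced central
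fiber. This pair is log canonical, so all fibers of $f$ are semi-log canonical. Thus the model is Calabi--Yau.
\end{proof}

\section{From families to Selling decompositions}\label{sec:necessary}

In this section we prove that (3) implies (1) in Theorem~\ref{thm:main}. Fix a normal finite cover $\pi:S\to\oA(n)$
and a model $f:\cX\to S$ that is equivariant or Calabi--Yau. By Serre's criterion $\cX$ is normal. Its pullback to a
further normal finite cover is a model of the same kind.

\begin{lemma}\label{lem:neron}
Let $D\subset S$ be a prime divisor. Every prime divisor $Y\subset\cX$ over $D$ corresponds birationally to a
component of the special fiber of the N\'eron model over $\cO_{S,D}$.
\end{lemma}

\begin{proof}
Work over $\cO_{S,D}$, with uniformizer $t$ and special fiber $\cX_0$. The morphism $f$ is smooth at the generic point
of $Y$, and the smooth locus of $f$ has a birational morphism $\nu$ to the N\'eron model. We must show that $\nu$ does
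not contract $Y$.

If $\cX$ is equivariant, then so is $\nu$. The special fiber of $G$ is connected, so it preserves $Y$. It acts
transitively on each component of the N\'eron model, so $Y$ dominates one of them.

If $\cX$ is Calabi--Yau, let $\omega$ generate the relative canonical bundle of the N\'eron model. Its divisor on
$\cX$ is vertical and $\bQ$-linearly trivial, hence equal to $c\cX_0$ for some $c$. As $\nu$ is a morphism, $c\ge0$.
The pair $(\cX,\cX_0)$ is log canonical, so $t^{-c}\omega\wedge dt/t$ has at most a simple pole along each component
of the N\'eron model. This gives $c\le0$. Thus $c=0$, and $\nu$ is \'etale at the generic point of $Y$.
\end{proof}

\begin{proposition}\label{prop:necessary}
The fan $\Sigma$ has a Selling decomposition.
\end{proposition}

\begin{proof}
\emph{Step 1: the polarization.} Let $\cL$ be an $f$-ample line bundle. The geometric generic fiber has Picard number
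one, so after squaring we may assume that $\cL$ is numerically equivalent to some $L_d$ on it. Then
$\cL\otimes L_d^{-1}$ defines a section of the dual abelian scheme over $S^\circ$. After replacing $S$ by a finite
cover, this section lifts through the isogeny defined by $L_d$. We compose the identification
$\cX|_{S^\circ}=A_{S^\circ}$ with the corresponding translation. This does not affect our hypotheses, and now $\cL$
agrees with $L_d$ over $S^\circ$ up to a line bundle from the base. Fix an isomorphism between them on the generic
fiber.

\emph{Step 2: a convex function for each divisor.} Let $\rho$ be a ray, and let $D\subset S$ be a prime divisor over
its boundary divisor. By Lemma~\ref{lem:neron}, the components of $\cX$ over $D$ are the $Y_u$, for $u$ in a nonempty
subset $I_D\subset N_\rho$ that is invariant under $B_D(N_\rho^\vee)$. Let $h_u$ be the multiplicity of
$L_d^{\mathrm{can}}\otimes\cL^{-1}$ along $Y_u$, and put
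\[
    \varphi_D(x)=\max_{u\in I_D}\Bigl(h_u-\tfrac d2B_D^{-1}(u)-\langle x,u\rangle\Bigr).
\]
This is a rational convex function on $(N_\rho)_\bR^\vee$, defined without reference to a chart. Substituting
$u+B_D\mu$ for $u$ shows that $\varphi_D\in\cP_d(B_D)$. By \eqref{eq:order}, a theta function $F$ of order $kd$ is
regular as a section of $\cL^k$ along all components over $D$ if and only if
\begin{equation}\label{eq:regular}
    \ord_DF_m\ge k\,\varphi_D(m/k)\qquad\text{for all }m\in M.
\end{equation}
If instead $D$ meets $S^\circ$, then \eqref{eq:regular} is again the condition for regularity, with $\varphi_D$ a
constant that is zero for almost all $D$.

Let $f_D$ be the degree of $D$ over its image, and set
\[
    \varphi_\rho=\frac1{\deg\pi}\sum_Df_D\bigl(\varphi_D-\varphi_D(0)\bigr),
\]
summing over the divisors above the boundary divisor of $\rho$. Since $\sum e_Df_D=\deg\pi$, we have
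$\varphi_\rho\in\cP_d(B_\rho)$. The assignment $\rho\mapsto\varphi_\rho$ is $\Gamma(n)$-equivariant.

\emph{Step 3: flatness gives linearity.} Let $\sigma\subset\cC_N$ be a maximal cone, let $o\in\cU_N$ be the
corresponding torus-fixed point, and let $s\in S$ lie over $o$. We work with analytic germs at $s$. As $f$ is flat, no
divisor of $\cX$ lies over a subset of codimension two in $S$. Since $\cX$ is normal, the stalk of $f_*\cL^k$ consists
of the theta functions with meromorphic coefficients that satisfy \eqref{eq:regular} for every local prime divisor
$D$. Each inequality involves a single coefficient. By \eqref{eq:theta} and the quasi-periodicity of $\varphi_D$, it
depends only on the class of $m$ modulo $kdM$. Therefore
\[
    (f_*\cL^k)_s\cong\bigoplus_{m\in M/kdM}\cO_S\Bigl(-\sum_D\lceil k\varphi_D(m/k)\rceil D\Bigr)_s,
\]
where $m$ runs over a set of representatives.

For $k\gg0$ the left side is free, because $f$ is flat. So every summand is free. Given $x\in M_\bQ$, take $k$ large
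and divisible and compare the summands for $m=kx$ and $m=0$. We find that $\sum_D(\varphi_D(x)-\varphi_D(0))D$ is
$\bQ$-Cartier at $s$. This divisor is supported on the boundary. Taking the norms of local equations at all points
over $o$ shows that the toric divisor $\sum_{\rho\subset\sigma}\varphi_\rho(x)V(\rho)$ is $\bQ$-Cartier at $o$. This
means that $B_\rho\mapsto\varphi_\rho(x)$ extends to a linear function on $\sigma$.

Thus every relation $\sum a_\rho B_\rho=0$ among the rays of $\sigma$ implies $\sum a_\rho\varphi_\rho=0$. By
Lemma~\ref{lem:hessian} and Remark~\ref{rmk:rays}, the numbers $\lambda_\ell(B_\rho)=\Lambda_\ell(\varphi_\rho)$
define a Selling decomposition.
\end{proof}

\section{Local families that do not globalize}\label{sec:global}

We first describe two cones that impose incompatible conditions, and then place them in a projective fan.

\begin{example}\label{ex:squares}
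Let $x,y$ be a basis of a primitive isotropic sublattice $N_0\subset V$. Put $B=x^2+y^2$,
$C=(x-y)^2+y^2$, and $C'=(x-y)^2+2y^2$, and consider the cones
\[
    \sigma=\langle x^2,\ (x-y)^2,\ B,\ C\rangle,\qquad
    \sigma'=\langle (x+y)^2,\ y^2,\ B,\ C'\rangle.
\]
Each is a cone over a quadrilateral, and the relations among the generators are
\[
    B+(x-y)^2=x^2+C,\qquad 2B+2y^2=(x+y)^2+C'.
\]
The defining expressions for $B$ and $C$ respect the first relation. The defining expression for $C'$, together with
$B=\frac12(x+y)^2+\frac12(x-y)^2$, respects the second.

No choice respects both. Indeed, a form of rank one has a unique decomposition, so the first relation gives
$\lambda_x(B)\ge1$ and the second gives $\lambda_{x+y}(B)\ge\frac12$. Evaluating $B=\sum\lambda_\ell(B)\ell^2$ at
$(x,y)=(1,0)$ would give $1\ge\frac32$.
\end{example}

\begin{lemma}\label{lem:embed}
For $n\gg0$ there is a projective fan $\Sigma$ of level $n$ that contains $\sigma$ and $\sigma'$, and in which every
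cone is the join of a simplicial cone with a face of a $\Gamma(n)$-translate of $\sigma$ or $\sigma'$.
\end{lemma}

\begin{proof}
For a form $ax^2+2bxy+cy^2$, put $\eta=3(a-c)-4b$. On the listed generators of $\sigma$ its values are $3,4,0,1$, and
on those of $\sigma'$ they are $-4,-3,0,-2$. Let
\[
    p_\pm=a+c\pm\eta/10,\qquad p=\min(p_+,p_-).
\]
Both $p_+$ and $p_-$ are at least $(a+c)/2$ on $\cC_{N_0}$. Rescale the seven generators so that $p=1$ on each, and
call the resulting set $Q_0$. On $Q_0$, the function $p_-$ attains its minimum $1$ exactly at the generators of
$\sigma$, and $p_+$ does so exactly at those of $\sigma'$.

Choose $h$ such that the forms in $hQ_0$ are integral. Only finitely many integral forms in $\cC_{N_0}$ have $p\le h$,
and we take $n$ so large that they are distinct modulo $n$. Let
\[
    Q=\Gamma(n)Q_0\cup\{10\ell^2\mid\ell\in V\text{ primitive}\}.
\]
Since $\Gamma(n)$ preserves congruence classes modulo $n$, the only points of $Q\cap\cC_{N_0}$ with $p\le1$ are those
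of $Q_0$.

The set $Q$ is a finite union of orbits of rational points, and it meets every ray of rank one. As for the perfect
cone fan, the cones over the bounded faces of the convex hulls of the sets $Q\cap\cC_N$ form a projective fan
$\Sigma_0$ of level $n$ \cite[Section II.5]{AMRT}. By the preceding paragraphs, it contains $\sigma$ and $\sigma'$.

Now subdivide $\Sigma_0$ at the barycenter of every cone that is not a face of a translate of $\sigma$ or $\sigma'$,
in order of decreasing dimension. These star subdivisions preserve invariance and projectivity, and the resulting
cones have the stated form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Take $\Sigma$ as in Lemma~\ref{lem:embed}. By Example~\ref{ex:squares} it has no Selling decomposition, at any level.
Theorem~\ref{thm:main} shows that no finite cover carries an equivariant or Calabi--Yau model.

Let $\Sigma_1$ be the subfan of cones containing no translate of $\sigma'$, and let $\Sigma_2$ be the subfan of cones
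containing no translate of $\sigma$. By the lemma, $\Sigma=\Sigma_1\cup\Sigma_2$, and the only relations among the
rays of a cone of $\Sigma_1$ are translates of the relation in $\sigma$. The forms $B$, $C$, and $C'$ are primitive
and distinct modulo $n$, so their rays lie in different orbits. By Remark~\ref{rmk:rays}, the decompositions of $B$
and $C$ in Example~\ref{ex:squares}, together with arbitrary choices on the other orbits of rays, give a Selling
decomposition on $\Sigma_1$. The same argument applies to $\Sigma_2$. After raising the level,
Proposition~\ref{prop:construct} gives models over both open sets.
\end{proof}

\section{Stable pairs}\label{sec:pairs}

In this section we prove Theorem~\ref{thm:pairs}. A model gives convex functions that vary linearly on each cone. For
stable pairs, their values at certain points must also vary linearly across the walls of $\Sigma$.

\subsection{A condition on stars}

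Fix a Lagrangian $N$. If $B$ is positive definite, the domains of linearity of $\varphi\in\cP_d(B)$ form a periodic
tiling of $M_\bR$ by polytopes. We call its vertices the \emph{vertices of $\varphi$}.

\begin{proposition}\label{prop:star}
Suppose that $\oA(n)$ supports stable pairs. Then there are an integer $d$ and functions $\varphi_B\in\cP_d(B)$, for
the rational positive definite $B\in\cC_N$, with the following properties.
\begin{enumerate}
    \item On each definite cone, $B\mapsto\varphi_B$ is linear modulo constants.
    \item Let $B$ lie in the relative interior of a definite cone $\tau$, and let $m,m'$ be vertices of $\varphi_B$.
        Then $B'\mapsto\varphi_{B'}(m)-\varphi_{B'}(m')$ is given by a single linear function on all cones containing
        $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
The generic fiber of $A$ has finite Mordell--Weil group \cite{Sil}. So, after replacing $\cD$ by a multiple, it is cut
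out on the generic fiber by a section $F=\sum F_mw^m$ of some $L_d$. A valuation $v$ of the field of meromorphic germs
at a point of $\cU_N$ defines a form $B_v(m,\mu)=v(q(m,\mu))$. If $B_v$ is positive definite, let
$\varphi_v\in\cP_d(B_v)$ be the lower convex envelope of $m\mapsto v(F_m)$, and let $T_v$ be its tiling. We write
$\varphi_B$ and $T_B$ when $v$ is the toric valuation $v_B$.

We use Alexeev's description of stable limits \cite[Section 5.7]{Ale}. If $v$ is the order of vanishing along an arc,
then the irreducible components of the stable limit of $(A_t,\epsilon\cD_t)$ correspond to the maximal cells of $T_v$
modulo $dM$.

Let $p\in O(\sigma)$ for a definite cone $\sigma$. Near $p$, take a log resolution of the boundary, the ideal of $p$,
and the divisors of the nonzero $F_m$. By \eqref{eq:theta}, only finitely many prime divisors are involved. Let
$\Delta$ be the set of valuations that are monomial on this resolution and are centered at $p$. It is a connected union
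of relatively open cones, on each of which every $v(F_m)$ is linear.

The values $v(F_m)$ at an integral point of $\Delta$ are attained by a general arc with the corresponding orders of
contact. All these arcs pass through $p$, so by hypothesis they have isomorphic stable limits. The loci where $T_v$ is
constant are defined by rational linear conditions, so each contains an integral point. Hence the number of maximal
cells of $T_v$ modulo $dM$ is constant on $\Delta$. For $v'$ near $v$, the tiling $T_{v'}$ refines $T_v$. It follows
that $T_v$ is a fixed tiling $T_p$ for all $v\in\Delta$. Comparing with a common resolution shows that $T_p$ does not
depend on the one chosen.

Let $m,m'$ be vertices of $T_p$. We claim that the divisor of $F_m/F_{m'}$ near $p$ lies in the boundary. Suppose that
$Z$ is a component not in the boundary. Its strict transform meets a divisor $E$ lying over $p$. For $r\geq0$, let
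$v_r\in\Delta$ be the monomial valuation with weight $1$ on $E$ and weight $r$ on $Z$. The form $B_{v_r}$ is
independent of $r$, so the values of $\varphi_{v_r}-\varphi_{v_r}(0)$ on $dM$ are too. By convexity, these functions
are uniformly bounded on compact sets. But
\[
    \varphi_{v_r}(m)-\varphi_{v_r}(m')=\ord_E(F_m/F_{m'})+r\ord_Z(F_m/F_{m'})
\]
is unbounded in $r$. This proves the claim. In particular, $F_m/F_{m'}$ is a character times a unit near $p$.

Let $B\in\sigma$ be rational and positive definite. The center of $v_B$ contains $p$, so for a suitable resolution
$v_B$ lies in the closure of $\Delta$. Passing to the limit, we see that $T_p$ refines $T_B$, and that
$\varphi_B(m)=v_B(F_m)$ for each vertex $m$ of $T_p$. By the claim, $v_B(F_m/F_{m'})$ is linear in $B\in\sigma$. This
proves (1).

In the situation of (2), $m$ and $m'$ are vertices of $T_p$ for every $p\in V(\tau)$. So the divisor of $F_m/F_{m'}$
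is toric in a neighborhood of the compact variety $V(\tau)$. Being principal, it has degree zero on each invariant
curve in $V(\tau)$. Hence its support function does not bend along any wall containing $\tau$. This proves (2).
\end{proof}

\subsection{The cone of the $D_4$ root system}

Identify $N$ with the lattice generated by $x_1,\dots,x_g$ and $\frac12(x_1+x_2+x_3+x_4)$. Consider the three frames
\[
    R_0=\{x_1,x_2,x_3,x_4\},\qquad R_\pm=\bigl\{\tfrac12(x_1+\epsilon_2x_2+\epsilon_3x_3+\epsilon_4x_4)\bigm|
    \epsilon_i\in\{1,-1\},\ \epsilon_2\epsilon_3\epsilon_4=\pm1\bigr\}.
\]
Up to sign, these twelve vectors and $x_5,\dots,x_g$ are the minimal vectors of $N$ for the metric in which the $x_i$
are orthonormal. So their squares span a cone $\Pi$ of the perfect cone fan, of dimension $g+6$. The relations among
the squares are generated by
\begin{equation}\label{eq:frames}
    \sum_{\ell\in R_0}\ell^2=\sum_{\ell\in R_+}\ell^2=\sum_{\ell\in R_-}\ell^2,
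\end{equation}
and triality permutes the three frames.

\begin{proposition}\label{prop:D4}
Suppose that $\Pi$ is a union of cones of $\Sigma$ whose rays are all rays of $\Pi$. Then $\oA(n)$ does not support
stable pairs.
\end{proposition}

\begin{proof}
Suppose that it does, and take $\varphi_B$ as in Proposition~\ref{prop:star}.

\emph{Step 1: the subdivision of $\Pi$.} On a maximal cone of the subdivision, extend $B\mapsto\varphi_B$ linearly to
the rays. Its value at $\ell^2$ lies in $\cP_d(\ell^2)$. So it is a convex function $\psi_\ell$ that depends only on
$\ell(x)$, and it bends along a nonempty periodic family of parallel hyperplanes, which we call the
$\ell$-hyperplanes. Such functions, for distinct $\ell$, are linearly independent modulo constants. Hence every
maximal cone is simplicial.

The form $B_0=x_1^2+\dots+x_g^2$ lies in the relative interior of $\Pi$. By \eqref{eq:frames}, the simplicial cone
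containing it in its relative interior is spanned by $x_5^2,\dots,x_g^2$ and the squares of a single frame. By
triality we may take this frame to be $R_0$. No maximal cone can then contain all of $R_+$ or all of $R_-$, so each
omits exactly one element of $R_+$ and one of $R_-$.

Fix a maximal cone, and let $\ell_*\in R_-$ be the element it omits. Its facets opposite to elements of $R_+$ contain
$B_0$, so they are interior to $\Pi$. Crossing them shows that for every $\ell\in R_+$, the cone $\sigma_\ell$
omitting $\ell$ and $\ell_*$ belongs to $\Sigma$. The intersections $\sigma_\ell\cap\sigma_{\ell'}$ are definite, so
the functions $\psi$ obtained from these four cones agree modulo constants.

\emph{Step 2: the vertices.} The variables $x_5,\dots,x_g$ split off, and we work in $\bR^4$. Call the arrangement of
the $x_i$-hyperplanes, $1\le i\le4$, the \emph{grid}. Its vertex set is a product $G_1\times\dots\times G_4$. Put
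\[
    h=\sum_{\ell\in R_0}\psi_\ell-\sum_{\ell\in R_+}\psi_\ell.
\]
Write $R_+=\{\ell_1,\ell_2,\ell_3,\ell_4\}$ in any order, and let $\tau=\sigma_{\ell_3}\cap\sigma_{\ell_4}$. Consider
the arrangement formed by the grid and the $\ell_1$- and $\ell_2$-hyperplanes. Its vertices are vertices of
$\varphi_B$ for $B$ in the relative interior of $\tau$. All eight squares from $R_0\cup R_+$ lie in cones containing
$\tau$. By Proposition~\ref{prop:star}(2) and \eqref{eq:frames}, $h$ takes the same value at all vertices of this
arrangement. We normalize the value to be zero.

We claim that each such vertex $v$ is a vertex of the grid. Let $E$ be the face of the grid containing $v$ in its
relative interior. On $E$ the function $h$ is concave, and it vanishes at $v$ and at the vertices of $E$. So $h=0$ on
$E$, and each convex function $\psi_\ell$, $\ell\in R_+$, is affine on $E$. Every hyperplane of the arrangement
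through $v$ therefore contains $E$. As $v$ is a vertex, $E=\{v\}$.

\emph{Step 3: parity.} Put $y_\ell=2\ell$ for $\ell\in R_+$. Choose a hyperplane of the family parallel to
$x_1+x_2+x_3+x_4=0$. By Step 2 it contains a vertex of the grid, which we move to the origin. Step 2 now gives
$-(G_i+G_j+G_k)\subset G_l$ whenever $\{i,j,k,l\}=\{1,2,3,4\}$. Since each $G_i$ contains $0$, the $G_i$ are all equal
to one discrete subgroup of $\bR$. Rescale so that it is $\bZ$.

For distinct $\ell,\ell'\in R_+$, any $\ell$-hyperplane and any $\ell'$-hyperplane meet two suitable grid hyperplanes
in a vertex. This vertex lies in $\bZ^4$, where $y_\ell\equiv y_{\ell'}\pmod2$. One of our hyperplanes passes through
the origin. It follows that each $\psi_\ell$, $\ell\in R_+$, viewed as a function of $y_\ell$, bends only at even
integers.

Let $c$ be an even integer, and let $e_1,e_2$ be the first two basis vectors of $\bZ^4$. Take the mixed second
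difference of $h$ on the square with vertices $ce_1$, $(c+1)e_1$, $ce_1+e_2$, and $(c+1)e_1+e_2$. It is zero, since $h$
vanishes on $\bZ^4$. The terms from $R_0$ contribute nothing. Neither do the two terms from $R_+$ with $\epsilon_2=1$,
because these $\psi_\ell$ are affine on $[c,c+2]$. The other two terms give
\[
    \sum_{\ell\in R_+,\ \epsilon_2=-1}\bigl(\psi_\ell(c+1)-2\psi_\ell(c)+\psi_\ell(c-1)\bigr)=0.
\]
Both summands are nonnegative, so neither function bends at $c$. As $c$ was arbitrary, neither bends at all. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
A subdivision of the perfect cone fan with no new rays satisfies the hypothesis of Proposition~\ref{prop:D4}. If it is
simplicial, it has a Selling decomposition by Remark~\ref{rmk:rays}.
\end{proof}

\begin{remark}
Projective simplicial subdivisions of this kind exist at every level $n\ge3$. Two minimal vectors of a lattice that
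are congruent modulo $n$ are equal, so no perfect cone has two rays in the same $\Gamma(n)$-orbit. One may therefore
take the star subdivisions at the orbits of rays, one orbit at a time.
\end{remark}

\end{document}
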